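# The Price of Beating Greedy Matching in Sublinear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a lower order term in the exponent, how far one can beat the greedy $\frac12$-approximation of maximum matching size in $n^{1+\epsilon}$ time. The best achievable ratio is $\frac12+\epsilon^{2/3+o(1)}$ as $\epsilon\to0$. Our algorithm improves exponentially on the $\frac12+2^{-O(1/\epsilon)}$ of Behnezhad, Roghani, Rubinstein, and Saberi [SODA'23]. It also gives a $0.54$-approximation in $\widetilde O(n^{3/2})$ time, where the best known ratio was $0.5109$.

Our lower bound shows that every constant ratio above $\frac12$ requires $n^{1+\Omega(1)}$ queries, so greedy is optimal among $n^{1+o(1)}$ time algorithms. Superlinear lower bounds were previously known only for ratios above $\frac23$.

## 1 Introduction

We study the problem of estimating the size $\mu(G)$ of a maximum matching of an $n$-vertex graph $G$ without reading most of $G$. Any constant approximation needs $\Omega(n)$ queries [PR07]. By locally simulating the random greedy matching [NO08, YYI09, ORRR12], Behnezhad [Beh21] obtained an (almost) $\frac12$-approximation in $\widetilde O(n)$ time.

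Every known improvement on $\frac12$ costs a polynomial factor. Behnezhad, Roghani, Rubinstein, and Saberi [BRRS23] achieved $\frac12+2^{-O(1/\epsilon)}$ in $O(n^{1+\epsilon})$ time. Mahabadi, Roghani, and Tarnawski [MRT25] achieved $0.5109$ in $\widetilde O(n^{3/2})$ time. Ratios close to $\frac23$ [BRR23, BKS23a] and, with additive error, close to $1$ [BKS23b] are possible in barely subquadratic time. Faster algorithms exist when the degrees are small [YYI09, CR26].

In the other direction, beating $\frac23$ takes $n^{1.2-o(1)}$ adjacency list queries [BRR23], and ratios close to $1$ take almost quadratic time [BRR24, ABRR25]. None of these bounds excludes a $\frac23$-approximation in $\widetilde O(n)$ time.

**Question 1.** *Can $\frac12$ be beaten by an absolute constant in $n^{1+o(1)}$ time? If not, what is the best ratio achievable in $n^{1+\epsilon}$ time?*

We show that the answer to the first part is no, and we answer the second for small $\epsilon$. Below, $\Delta$ and $\bar d$ are the maximum and average degrees. The query models are defined in Section 3.

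> **Theorem 1.1.** For every constant $\epsilon>0$ there is a constant $\delta>0$, with $\delta\ge\epsilon^{2/3+o(1)}$ as $\epsilon\to0$, such that the following approximations of $\mu(G)$ can be computed w.h.p. in general graphs:
>
> 1. a $(\frac12+\delta)$-approximation in the adjacency list model in $\widetilde O(n+\Delta^{1+\epsilon})$ time;
> 2. a $(\frac12+\delta,o(n))$-approximation in the adjacency list model, given $\Delta$, in $\widetilde O(1+\bar d\Delta^{\epsilon})$ time;
> 3. a $(\frac12+\delta,o(n))$-approximation in the adjacency matrix model in $\widetilde O(n^{1+\epsilon})$ time.
>
> For $\epsilon=\frac12$ one can take $\delta=0.04$.

> **Theorem 1.2.** There is an absolute constant $c>0$ such that for every constant $\delta\in(0,\frac12)$, computing a $(\frac12+\delta,o(n))$-approximation of $\mu(G)$ with probability $\frac23$ requires
> $$\Omega\big(n^{1+c\,\delta^{3/2}/\log(1/\delta)}\big)$$
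> queries. This holds even if $G$ is bipartite and both kinds of queries are allowed.

Some remarks on these results:

- Together they show that a $(\frac12+\delta)$-approximation has complexity $n^{1+\delta^{3/2+o(1)}}$, where the $o(1)$ refers to $\delta\to0$.
- In particular, the ratio $\frac12$ of [Beh21] is optimal for $n^{1+o(1)}$ time.
- The constants hidden in Theorem 1.1 depend only on $\epsilon$, but they are of tower type. The exponent of the polylogarithmic factor also depends on $\epsilon$.

#### On the Optimality of Greedy in Other Settings

Assadi, Jiang, and Xiang [AJX26] recently proved that greedy is optimal for single-pass semi-streaming matching, through constant-size objects called blueprints. Tang and Zhang [TZ26] deduced the same for online vertex cover under edge arrivals. The template in Section 7.1 plays the role of a blueprint, and those works inspired its construction. They do not give query lower bounds, which need a different hiding mechanism.

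## 2 Technical Overview

### 2.1 The Exponential Loss in Earlier Techniques

Running one matching oracle on top of another multiplies their costs. The algorithm of [BRRS23] avoids this by interleaving the two. Its analysis splits the greedy matching into $O(1/\epsilon)$ classes by rank, and augments a single class that is much larger than all later classes combined. That class may hold only a $2^{-O(1/\epsilon)}$ fraction of the edges.

### 2.2 Our Contribution: Colors and Martingales

**The algorithm.** We build a bounded-degree subgraph $H$ in a large constant number of rounds. In each round, every edge is sampled with its own probability, and we compute a greedy matching of the sample for every set of pairs of vertex colors. An edge that is eligible for one of these matchings, but is left untouched by it, has its probability multiplied by a factor $K$. Otherwise the edge is *blocked*. This reweighting is in the spirit of [Cla95, Ass24]. The colors are then refined along the matchings.

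Each round makes local simulation only $\widetilde O(K)$ times more expensive. So in $n^{1+\epsilon}$ time we can run $1+\epsilon$ times as many rounds as it takes a probability to reach one. Every edge outside $H$ is then blocked in an $\Omega(\epsilon)$ fraction of the rounds.

**The approximation.** Suppose for now that $H$ is bipartite, and fix a minimum vertex cover of $H$. Let $X_t(v)$ be the density of the cover in the color class of $v$ in round $t$. This is a martingale. By an energy increment argument, as in regularity lemmas, a typical blocked edge $uv$ satisfies $X_t(u)+X_t(v)\gtrsim1$. When this is nearly tight, the futures of the two classes are mirror images. Hence $L=O(\epsilon^{-1}\log(1/\epsilon))$ random rounds account for almost all of a maximum matching of $G$.

Suppose that this matching is $2-h$ times larger than the cover. We show that the martingale must then cross a window of width $\sqrt h$ around $\frac12$ in $O(L\sqrt h)$ steps. The mirror symmetry also forces it to cross like a random walk of step size about $h$, which takes about $1/h$ steps. Thus $L\gtrsim h^{-3/2}$.

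**The lower bound.** Conversely, we design a random walk that attains the factor $2-O(h)$ in $O(h^{-3/2}\log(1/h))$ steps. Each vertex of the hard graph carries a trajectory of this walk, and each further step is $n^{\Omega(1/L)}$ times more expensive to learn. The useful edges hide among far more numerous edges whose endpoints have mirrored futures. We borrow dummy vertices from [PR07], correlation decay from [BRR23], and a hierarchy of degrees from [BRR24].

## 3 Preliminaries

**Notation.** We write $[k]=\{1,\dots,k\}$, and $\widetilde O$ hides $\operatorname{poly}\log n$ factors. A function $y:V\to[0,1]$ *covers* an edge $uv$ if $y(u)+y(v)\ge1$.

**Problem definition.** An adjacency list query $(v,i)$ returns the $i$-th neighbor of $v$, if it exists. Degrees can thus be found by binary search. An adjacency matrix query tells whether two given vertices are adjacent. A number $\widetilde\mu$ is an $(\alpha,b)$-approximation if $\alpha\mu(G)-b\le\widetilde\mu\le\mu(G)$, and an $\alpha$-approximation if this holds with $b=0$.

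**Matchings.** By the Tutte–Berge formula, every graph $H$ has a vertex set $W$ with $\mu(H)=|W|+\sum_C\lfloor|C|/2\rfloor$, where $C$ ranges over the components of $H-W$. We also use the following standard fact (cf. [NO08]).

**Proposition 3.1.** *Fix $\gamma>0$ and a constant degree bound. Every graph $H$ obeying the bound has a random matching of expected size at least $(1-\gamma)\mu(H)$ in which the status of each vertex is determined by a constant-radius ball around it and the random choices in that ball.*

*Proof.* Start from the empty matching. Repeatedly give random priorities to all augmenting paths of length $O(1/\gamma)$, and apply each one that beats all those it intersects. While the matching is smaller than $(1-\gamma/2)\mu(H)$, there are $\Omega(\gamma\mu(H))$ such paths, and each is applied with constant probability. Constantly many repetitions therefore suffice. ∎

**Greedy matching.** Suppose that the edges of a graph $\Gamma$ have ranks and that we can *test* whether an edge belongs to a subgraph $G'$. The *greedy oracle* finds the partner of $v$ in the greedy matching of $G'$. It tests the edges $vu$ of $\Gamma$ in increasing order of rank. For each one in $G'$, it recursively decides whether $u$ is matched by an edge of smaller rank, and it stops at the first $u$ that is not. Within one execution it remembers how far each list has been scanned, so no list entry is handled twice.

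**Proposition 3.2.** *Let $G'$ be fixed and let the order of the ranks be uniformly random. For each edge $e$ of $\Gamma$, the expected number of start vertices whose execution tests $e$ is $O(\log n)$.*

*Proof.* For $e\in G'$ this is [Beh21, Lemma 3.8], since edges outside $G'$ do not affect the recursion. For $e=uv\notin G'$, add to $G'$ a pendant edge at $u$ with the rank of $e$. An execution reaches $e$ from $u$ exactly when the modified execution reaches the pendant edge. The same holds for $v$. ∎

**Proposition 3.3** ([ORRR12], [Beh21, Appendix A])**.** *Given adjacency list access to $\Gamma$, independent uniform ranks can be generated on demand so that, w.h.p., listing the $i$ lowest-ranked edges of any vertex takes $\widetilde O(i)$ time.*

## 4 A Meta Algorithm for Beating the $\frac12$-Approximation

### 4.1 The Algorithm

The parameters are integer constants $k\ge2$ and $Z$, where $Z$ is sufficiently large in terms of $k$. Let $T=(k+1)Z$, and let $K\ge2$ be the smallest power of two with $K^{kZ}\ge\Delta$.

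> **Algorithm 1.** Let $H$ be empty. Give all vertices the same color $\chi_1$, and set $p_1(e)=K^{1-kZ}$ for every edge $e$ of $G$. For $t=1,\dots,T$:
>
> 1. Sample each edge $e$ independently with probability $p_t(e)$, and give it a uniform rank in $[0,1]$.
> 2. For every symmetric relation $\mathcal R$ on the possible values of $\chi_t$, call an edge $uv$ *eligible* for $\mathcal R$ if $(\chi_t(u),\chi_t(v))\in\mathcal R$. Let $M_{t,\mathcal R}$ be the greedy matching of the sampled eligible edges. Add all these matchings to $H$.
> 3. Call an edge *exposed* if, for some $\mathcal R$ for which it is eligible, both its endpoints are unmatched in $M_{t,\mathcal R}$. Otherwise call it *blocked*.
> 4. If $e\in H$, set $p_{t+1}(e)=0$. Otherwise set $p_{t+1}(e)=Kp_t(e)$ if $e$ is exposed, and $p_{t+1}(e)=p_t(e)$ if it is blocked.
> 5. Let $\chi_{t+1}(v)$ consist of $\chi_t(v)$ and, for each matching built so far, the $\chi_t$-color of the partner of $v$ in it (or a blank).
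>
> Return $H$.

The number of possible colors, the number of matchings, and the maximum degree of $H$ are bounded by a function of $T$ alone. A sampled edge is always blocked. So the probabilities never exceed one, and an edge outside $H$ is exposed fewer than $kZ$ times.

**Observation 4.1.** *Every edge of $G$ outside $H$ is blocked in at least $Z=T/(k+1)$ rounds.*

### 4.2 The Approximation Guarantee

**Theorem 4.2.** *For every outcome of the random choices in Algorithm 1:*

*(a) $\mu(H)\ge(\frac12+k^{-2/3-o(1)})\mu(G)$ as $k\to\infty$;*

*(b) $\mu(H)\ge0.542\,\mu(G)$ if $k=2$.*

#### 4.2.1 Basic Notation and Definitions

Fix a run of the algorithm, a maximum matching $M^\star$ of $G$, and parameters $h,\beta\in(0,1)$ that do not depend on $Z$. Write $\mu=|M^\star|$.

**Claim 4.3.** *There is $y:V\to[0,1]$ of total weight $\tau\le(1+h/10)\mu(H)$ that covers $M^\star\cap H$ and all but $O(\mu/h)$ edges of $H$.*

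*Proof.* Take a Tutte–Berge set $W$ of $H$ and put $y=1$ on $W$. Put $y=\frac12$ on the components of $H-W$ with at least $1+10/h$ vertices. In each smaller component, put $y=1$ on one endpoint of each edge of $M^\star\cap H$ inside it, and $y=0$ elsewhere. Each component $C$ gets weight at most $(1+h/10)\lfloor|C|/2\rfloor$. Uncovered edges lie inside the small components, and such a component has $O(\lfloor|C|/2\rfloor/h)$ edges. ∎

Let $X_t(v)$ be the average of $y$ over the $\chi_t$-class of $v$. We add a formal round $\infty$, in which the classes are singletons and $X_\infty=y$. Since each coloring refines the previous one, the increments of $X_t$ are orthogonal in $\mathbb R^V$, and
$$\sum_{t\le T}\|X_{t+1}-X_t\|^2\le\|y\|^2\le2\mu. \tag{1}$$

**Definition 4.4.** A *martingale of length $L$* on $V$ consists of partitions $\mathcal F_1,\dots,\mathcal F_L$, each refining the previous one, and the class averages $X_1,\dots,X_L$ of one function $V\to[0,1]$. Its *weight* is $\sum_vX_j(v)$, which does not depend on $j$.

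Vertices $u,v$ are *compatible at time $j$* if the uniform distributions on their $\mathcal F_j$-classes have a coupling $(u',v')$ with
$$\Pr\big[\exists i>j:\ |X_i(u')+X_i(v')-1|>\beta\big]\le\frac2\beta\big(X_j(u)+X_j(v)-1+h\big). \tag{2}$$
In particular, compatibility implies $X_j(u)+X_j(v)\ge1-h$.

For $S\subseteq[T]$, let $\mathcal X_S$ be the martingale formed by the rounds in $S\cup\{\infty\}$. It has weight $\tau$. An edge of $M^\star\setminus H$ is *$S$-bad in round $t$* if it is blocked in round $t$, but its endpoints are not compatible at that round in $\mathcal X_{S\cup\{t\}}$.

#### 4.2.2 The Main Argument

The proof rests on two lemmas, which we prove in Sections 4.2.3 and 4.2.4.

**Lemma 4.5.** *The number of pairs $(e,t)$ such that $e$ is $S$-bad in round $t$ is at most*
$$C\Big(\mu+T\sum_{i\in S}\|X_{i+1}-X_i\|^2\Big),$$
*where $C$ depends only on $h$, $\beta$, and $|S|$.*

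**Lemma 4.6.** *Fix $\gamma\in(0,\frac1{20})$, let $h$ be sufficiently small, and set $q=\lceil h^{-\gamma}\rceil$ and $\beta=q^4h$. Consider a martingale of weight $\tau$ and length $L<h^{-3/2+13\gamma}$. Any family of disjoint pairs of vertices, each compatible at some time, has at most $(2-h)\tau$ members.*

*Proof of Theorem 4.2(a).* Fix $\gamma$, set $h=k^{-1/(3/2-14\gamma)}$, and take $\beta$ from Lemma 4.6. Draw $\lceil(k+1)\ln(10/h)\rceil$ independent uniform rounds, and let $S$ be the set of rounds drawn. By Observation 4.1, an edge of $M^\star\setminus H$ is blocked in some drawn round with probability at least $1-h/10$.

Fix one draw, and apply Lemma 4.5 to the set of the other draws. By (1), the expected number of edges that are bad in the fixed draw is $O(\mu/T)$, with a constant independent of $T$. The edges of $M^\star\cap H$ are compatible at round $\infty$, because $y$ covers them. So for large $Z$ there is a choice of $S$ for which at least $(1-h/5)\mu$ edges of $M^\star$ are compatible at some time of $\mathcal X_S$.

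For large $k$, the length of $\mathcal X_S$ is less than $h^{-3/2+13\gamma}$. Lemma 4.6 gives
$$(1-h/5)\mu\le(2-h)\tau\le(2-h)(1+h/10)\mu(H),$$
and so $\mu(H)\ge(\frac12+\frac h{20})\mu$. Since $\gamma$ can be arbitrarily small, (a) follows. ∎

*Proof of Theorem 4.2(b).* Here $T=3Z$. Take $S=\emptyset$, $\beta=\frac12$, and $h$ small. Draw $\theta\in[\frac14,\frac34-h]$ and $i\in[Z]$ uniformly. Let $\rho(v)$ be the $i$-th round $t\le T$ with $X_t(v)\ge\theta$, or $\infty$ if there is no such round. Put $Y(v)=\Pr[\rho(v)<\infty]$.

Suppose that $uv\in M^\star\setminus H$ is bad in $z$ rounds. Then in at least $Z-z$ rounds we have $X_t(u)\ge\theta$ or $X_t(v)\ge1-h-\theta$. Since $\theta$ and $1-h-\theta$ have the same law, $Y(u)+Y(v)\ge1-z/Z$. By Lemma 4.5 and Claim 4.3, the function $Y+(1-Y)y$ covers $M^\star$ up to a total deficit of $C\mu/Z$. Each set $\{v:\rho(v)=t\}$ is a union of $\chi_t$-classes, on each of which $y/X_t$ averages to one. Therefore
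$$(1-C/Z)\mu\le\sum_v\big(Y+(1-Y)y\big)(v)=\sum_vy(v)\Big(1+\mathbf E\Big[\frac1{X_{\rho}(v)}-1;\ \rho(v)<\infty\Big]\Big).$$

Fix $v$. The last expectation can only grow if we sort $X_1(v),\dots,X_T(v)$ in increasing order. After sorting, the first (at most) $Z$ entries that are at least $\theta$ have distinct indices modulo $Z$. So we may instead draw a uniform residue, and stop at the first of its three entries $\theta_1\le\theta_2\le\theta_3$ that is at least $\theta$. We may raise these entries to at least $\theta_0=\frac14$. The integral over $\theta$ is then at most
$$\sum_{j=1}^3(\theta_j-\theta_{j-1})\Big(\frac1{\theta_j}-1\Big)=\frac{13}4-\Big(\frac{\theta_0}{\theta_1}+\frac{\theta_1}{\theta_2}+\frac{\theta_2}{\theta_3}+\theta_3\Big)\le\frac{13}4-2\sqrt2$$
by the AM–GM inequality. The density of $\theta$ is $1/(\frac12-h)$. Taking $h$ small and then $Z$ large, our bound on $\mu/\mu(H)$ approaches $\frac{15}2-4\sqrt2<1.844$. ∎

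#### 4.2.3 Proof of Lemma 4.5

Hidden constants in this proof depend only on $h$, $\beta$, and $|S|$. Compatibility at round $t$ is a symmetric property of the two colors. Let $\mathcal R_t$ be the set of incompatible color pairs, and let $M_t=M_{t,\mathcal R_t}$. An edge that is bad in round $t$ is blocked and eligible for $\mathcal R_t$, so it has an endpoint in $V(M_t)$. It therefore suffices to bound $\sum_t|V(M_t)|$.

Define $f(v)=(\lfloor8X_i(v)/\beta\rfloor)_{i\in S\cup\{\infty\}}$. It takes $O(1)$ values and is nonzero on $O(\mu)$ vertices. Let $\nu_t(v)$ be the distribution of $f$ on the $\chi_t$-class of $v$. Applying orthogonality to the indicator of each nonzero value of $f$ gives
$$\sum_t\sum_v\|\nu_{t+1}(v)-\nu_t(v)\|_1^2=O(\mu).$$
For $u\in V(M_t)$, let
$$\mathrm{err}_t(u)=\|\nu_{t+1}(u)-\nu_t(u)\|_1+\sum_{i\in S\cup\{t\}}|X_{i+1}(u)-X_i(u)|+\mathbf 1[y\text{ does not cover the }M_t\text{-edge of }u].$$
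Matchings from different rounds are edge-disjoint. So Claim 4.3 and (1) give
$$\sum_t\sum_{u\in V(M_t)}\mathrm{err}_t(u)^2=O\Big(\mu+T\sum_{i\in S}\|X_{i+1}-X_i\|^2\Big).$$
By Cauchy–Schwarz, it remains to show that $\mathrm{err}_t$ has average at least $h/8$ on $V(M_t)$.

Fix an ordered pair of colors $(A,B)$ that occurs in $M_t$. Let $(u,v)$ be a uniform oriented edge of $M_t$ with these colors, and put $\bar e=\mathbf E[\mathrm{err}_t(u)+\mathrm{err}_t(v)]$. We show that $\bar e\ge h/4$. Let $x=X_t(u)+X_t(v)-1$, which is a constant.

By Step 5, each of $u$ and $v$ is uniform on a union of $\chi_{t+1}$-classes. Thus $\mathbf E\,y(u)=\mathbf E\,X_{t+1}(u)$, and likewise for $v$. It follows that
$$\mathbf E|y(u)+y(v)-1|\le\mathbf E[y(u)+y(v)-1]+2\Pr[uv\text{ is not covered}]\le x+\bar e.$$
For $i>t$ let $W_i=\mathbf E[y(u)+y(v)\mid\chi_i(u),\chi_i(v)]$, and let $W_\infty=y(u)+y(v)$. By Doob's maximal inequality, $\max_i|W_i-1|\le\beta/2$ except with probability $\frac2\beta(x+\bar e)$.

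Again by Step 5, the pair $(\chi_i(u),\chi_i(v))$ is determined by $\chi_{i+1}(u)$, and also by $\chi_{i+1}(v)$. Hence $W_i$ is the conditional expectation of $X_{i+1}(u)+X_{i+1}(v)$ given this pair, and
$$\sum_{i\in S,\,i>t}\mathbf E|W_i-X_i(u)-X_i(v)|\le\bar e.$$
So, except with an additional probability $4\bar e/\beta$, we have $|X_i(u)+X_i(v)-1|\le3\beta/4$ for all $i>t$ in $S\cup\{\infty\}$.

Finally, the law of $f(u)$ is $\mathbf E\,\nu_{t+1}(u)$, and likewise for $v$. We can therefore couple $(u,v)$ with vertices $u',v'$ that are uniform on the classes $A,B$, so that $f(u')=f(u)$ and $f(v')=f(v)$ except with probability $\bar e$. Equal values of $f$ force the corresponding values of $X_i$ to be within $\beta/8$. For this coupling, the left side of (2) is at most $\frac2\beta(x+4\bar e)$. Since $A$ and $B$ are incompatible, $4\bar e>h$. ∎

#### 4.2.4 Proof of Lemma 4.6

Suppose that the family has more than $(2-h)\tau$ pairs. Then $\tau>0$. Fix a time of compatibility for each pair. Give every vertex mass $1/\tau$, and write $\int$ for sums weighted by mass, so that $\int X_j=1$. We count each pair in both orientations, each of mass $1/\tau$. The oriented pairs have total mass at least $4-2h$.

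Let $s=\sqrt h$, $c_0=(1-h)/2$, and $\bar\theta=1-h-\theta$. All thresholds $\theta$ below are within $3s$ of $c_0$. Let $X^*=\max_jX_j$, and let $N(\theta)$ be the mass of $\{X^*\ge\theta\}$. Let $\rho_\theta$ be the first time $j$ with $X_j\ge\theta$, or $\infty$ if there is none. In this section $X_\infty$ and $\mathcal F_\infty$ mean $X_L$ and $\mathcal F_L$. Define
$$\xi_\theta=X_{\rho_\theta}-\theta\,\mathbf 1[\rho_\theta<\infty]\ge0.$$
By optional stopping, $\int\xi_\theta=1-\theta N(\theta)$. In particular, $N(\theta)\le1/\theta$.

**Claim 4.7.** *We have $N(\theta)=1/\theta-O(h)$ and $\int\xi_\theta=O(h)$. Apart from mass $O(h)$, every $u$ with $X^*(u)\ge\theta$ has a partner $v$ with $X^*(v)<\bar\theta$.*

*Proof.* Every oriented pair $(u,v)$ has $X^*(u)\ge\theta$ or $X^*(v)\ge\bar\theta$. So the pairs with $X^*(u)\ge\theta$ and $X^*(v)<\bar\theta$ have mass at least $4-2h-1/\bar\theta=1/\theta-O(h)$. All three statements follow from $N(\theta)\le1/\theta$. ∎

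Let $\Omega=\{X^*\ge c_0-3s\}$, and let $\mathcal P$ be the uniform distribution on $\Omega$. By Claim 4.7, $\Omega$ has mass $2+O(s)$, and all but $O(s)$ of it reaches $c_0+3s$. Let $D(v)$ be the number of times $j<\rho_{c_0+s}$ with $X_j(v)\ge c_0-s$. We derive contradictory upper and lower bounds on $D$.

**Claim 4.8.** *With probability at least $0.9$ under $\mathcal P$, we have $D=O(sL)$.*

*Proof.* Let $\sigma_j=s(1+j/L)$, and let $\rho^\pm$ be the first time $j$ with $X_j\ge c_0\pm\sigma_j$. Every oriented pair $(u,v)$ has $\rho^+(u)<\infty$ or $\rho^-(v)<\infty$. So the masses of $\{\rho^+<\infty\}$ and $\{\rho^-<\infty\}$ sum to at least $4-2h$. The second set contains the first and exceeds it by mass $O(s)$. Optional stopping at both times gives
$$2\ge\int_{\rho^+<\infty}(c_0+\sigma_{\rho^+})+\int_{\rho^-<\infty}(c_0-\sigma_{\rho^-})\ge c_0(4-2h)+\frac sL\int_{\rho^+<\infty}(\rho^+-\rho^-)-O(s^2).$$
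The last integral is therefore $O(sL)$. Since $D\le\rho^+-\rho^-$ when $\rho^+<\infty$, Markov's inequality finishes the proof. ∎

For the lower bound, say that $w$ has a *record near $\theta$ at time $j$* if $X_j(w)\ge\theta-\beta$ and $X_i(w)\le\theta+\beta$ for all $i\le j$. The next claim says that the future of a typical trajectory, reflected at a record, is again the future of a typical trajectory.

**Claim 4.9 (reflection at $\theta$).** *Let $|\theta-c_0|\le2s$. There is a random triple $(w,w',j)$ in which $w$ and $w'$ both have law $\mathcal P$, and with probability $1-O(1/q)$:*

- *at time $j$, $w$ has a record near $\theta$ and $w'$ has a record near $\bar\theta$;*
- *$|X_i(w)+X_i(w')-(1-h)|\le2\beta$ for all $i\ge j$.*

*Proof.* Split $[\theta,\theta+\beta)$ into $q^3$ cells $I=[a,a+b)$ of width $b=qh$. The mirror cell of $I$ is $I'=[\bar a-b,\bar a)$. Call an oriented pair $(u,v)$ *$I$-regular* if $X^*(u)\in I$ and $X^*(v)\in I'$. At the time $j$ of such a pair, the inequality $X_j(u)+X_j(v)\ge1-h$ forces $X_j(u)\in I$ and $X_j(v)\in I'$.

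Every pair with $X^*(u)\in I$ has $X^*(v)>\bar a-b$. So by Claim 4.7 the $I$-regular pairs have mass
$$N(a)-N(a+b)-O(h)=\frac b{a(a+b)}\pm O(h).$$

Pick a uniform pair among those that are regular for some cell. Let $j$ be its time, and draw $(w,w')$ from its coupling in (2). The first property in the claim always holds, because the history up to time $j$ is constant on $\mathcal F_j$-classes. The second fails with probability at most $2b/\beta$. It remains to show that the laws of $w$ and $w'$ are within $O(1/q)$ of $\mathcal P$ in total variation, since we can then correct them on an event of that probability. By symmetry it suffices to treat $w$.

Let $\lambda_{I,j}(w)$ be the fraction of the $\mathcal F_j$-class of $w$ made up of first members of $I$-regular pairs with time $j$. It vanishes unless $X_j\in I$ and $j<\rho_{a+b}$. Put $\Lambda_I=\sum_j\lambda_{I,j}$. The law of $w$ is proportional to $\sum_I\Lambda_I$, and $\int\Lambda_I$ is the mass of the $I$-regular pairs.

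Let $\sigma$ be a stopping time, and let $E\in\mathcal F_\sigma$ be a set on which $\sigma$ is finite, $X_\sigma\ge a$, and $\sigma\le\rho_{a+b}$. Write $|E|$ for its mass. Optional stopping gives $a|E|\le(a+b)\,|E\cap\{\rho_{a+b}<\infty\}|+\int\xi_{a+b}$. Hence
$$\int_E\sum_{j\ge\sigma}\lambda_{I,j}\le|E\cap\{\rho_{a+b}=\infty\}|\le\frac b{a+b}|E|+O(h). \tag{3}$$

We use (3) twice. First let $\widetilde\Lambda_I=\min(\Lambda_I,qb)$, and let $\sigma$ be the first time a partial sum of the $\lambda_{I,j}$ exceeds $qb$. The set $\{\sigma<\infty\}$ has mass $O(1/q)$ by Markov's inequality. So (3) gives $\int(\Lambda_I-\widetilde\Lambda_I)=O(b/q+h)=O(h)$.

Next let $m_I=\mathbf E[\widetilde\Lambda_I\mid\mathcal F_{\rho_a}]$. By (3) with $\sigma=\rho_a$, the positive part of $m_I-\frac b{a+b}\mathbf 1[\rho_a<\infty]$ has integral $O(h)$. The whole difference has integral at least $-O(h)$, so its $L^1$ norm is $O(h)$. It follows that $\int|m_I-2b\mathbf 1_\Omega|=O(h+bs)$.

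Each $\widetilde\Lambda_I$ is $\mathcal F_{\rho_{a+b}}$-measurable, so the functions $\widetilde\Lambda_I-m_I$ are orthogonal. They are supported on $\Omega$, and each has squared $L^2$ norm at most $qb\int\Lambda_I=O(qb^2)$. Their sum therefore has $L^1$ norm $O(q^2b)$. Altogether, since $s\le1/q$,
$$\int\Big|\sum_I\Lambda_I-2\beta\mathbf 1_\Omega\Big|=O(q^2b)+q^3\cdot O(h+bs)=O(\beta/q).\qquad∎$$

We now iterate reflections. A *word* is an alternating sequence $a_1>a_2<a_3>\cdots$ of $\ell\le q$ points within $s$ of $c_0$, with consecutive gaps larger than $4\beta$. To *run* the word, draw $w_0$ from $\mathcal P$. Then, for $i=1,\dots,\ell$, draw $(w_i,j_i)$ from the law of $(w',j)$ given $w=w_{i-1}$. Here we use the reflection at $a_i$ for odd $i$ and at $\bar a_i$ for even $i$. Every $w_i$ has law $\mathcal P$. Let $\eta=2q\beta$.

**Claim 4.10.** *With probability $1-O(\ell/q)$, we have $j_1<\dots<j_\ell$ and the trajectory $X=X(w_0)$ satisfies the following.*

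- *$|X_{j_i}-a_i|\le\eta$ for all $i$, and $X\le a_1+\eta$ up to time $j_1$.*
- *If $a_i<a_{i+1}$, then $X\le a_{i+1}+\eta$ on $[j_i,j_{i+1}]$.*
- *If $a_i>a_{i+1}$, then $X\le a_i+q(a_i-a_{i+1})+\eta$ on $[j_i,j_{i+1}]$.*

*Proof.* Assume that all $\ell$ reflections succeed. At times $j_i$ and $j_{i+1}$, the vertex $w_i$ has records near $a_i<a_{i+1}$ if $i$ is even, and near $\bar a_i<\bar a_{i+1}$ if $i$ is odd. Thus $j_i<j_{i+1}$. From time $j_i$ on, $X(w_0)$ is within $2i\beta$ of $X(w_i)$ for even $i$, and of $1-h-X(w_i)$ for odd $i$. This gives the first two items.

For the third, take thresholds $\theta<\theta'$ and $R>0$. Let $E$ be the set of vertices whose trajectory falls to $\theta-R$ or below at some time in $[\rho_\theta,\rho_{\theta'})$. Start at $\rho_\theta$, and stop at the first such fall, at $\rho_{\theta'}$, or at $L$, whichever comes first. This gives
$$\theta N(\theta)\le\theta'N(\theta)+\int\xi_{\theta'}-R|E|,$$
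so $\mathcal P(E)=O((\theta'-\theta+h)/R)$. For odd $i$, apply this to $w_i$ with $\theta=\bar a_i-\beta$, $\theta'=\bar a_{i+1}+2\beta$, and $R=q(a_i-a_{i+1})$. The third item then fails for this $i$ with probability $O(1/q)$. ∎

Call a word *successful* if the conclusion of Claim 4.10 holds. We construct many words whose successful runs end at different times. Constants may now depend on $\gamma$.

Let $R_i=s/(8q)^i$, and let $r$ be the largest index with $R_r\ge4\eta$. Then $1\le r=O(1)$ and $R_r<64q^6h$. Choose a center $c\in c_0+R_r\mathbb Z$ with $|c-c_0|\le s/4$, and positive integers $n_1,\dots,n_r\le q/C$. Form the word that, for $i=1,\dots,r$ in turn, repeats the two points $c+R_i,\ c-R_i$ exactly $n_i$ times. For a large constant $C$, each such word is successful with probability at least $0.9$. Up to constant factors, the number of words is at least
$$\frac s{R_r}\,q^r\gtrsim\Big(\frac s{R_r}\Big)^2\gtrsim\frac1{hq^{12}}.$$

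Run all the words from the same $w_0$, using the same draws on common prefixes. Up to the end of a successful word, $X(w_0)\le c+(2q+1)R_1+\eta<c_0+s$. At its last time, $X(w_0)$ is within $\eta$ of $c-R_r$. So this time is counted by $D(w_0)$, and successful words with different centers end at different times.

Now take two successful words with the same center. Let $i$ be the first index where their counts differ, say $n_i<n_i'$. Their common prefix ends with $c-R_i$, at a common time $j$. From $j$ until the end of the first word,
$$X(w_0)\le c+(2q+1)R_{i+1}+\eta<c+R_i-\eta.$$
At the next time of the second word, $X(w_0)\ge c+R_i-\eta$. So the second word ends strictly later.

Thus $D(w_0)$ is at least the number of successful words. With probability at least $0.8$, half of the words or more are successful. Together with Claim 4.8, this gives $sL\gtrsim1/(hq^{12})$, that is, $L\gtrsim h^{-3/2+12\gamma}$. For small $h$ this contradicts the assumption on $L$, and Lemma 4.6 follows. ∎

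## 5 A Local Query Algorithm and its Complexity

To treat both models at once, suppose that we have adjacency list access to a *host graph* $\Gamma\supseteq G$ on $V$ with $m$ edges, and that one query tells whether a host edge is in $G$. Set $p_t=0$ outside $G$. Hidden constants may now depend on $T$.

**Theorem 5.1.** *There is an oracle that returns the edges of $H$ at a given vertex. Its expected running time, summed over all vertices, is $\widetilde O(n+m\Delta^{1/k})$.*

### 5.1 The Oracles

A *stage* is a pair $(t,\sigma)$ with $t\in[T]$ and $\sigma\in\{1/K,2/K,4/K,\dots,1\}$. There are $O(\log n)$ stages, which we order lexicographically. An edge is *$\sigma$-exposed* in round $t$ if, for some $\mathcal R$ for which it is eligible, neither endpoint is matched in $M_{t,\mathcal R}$ by an edge of rank at most $\sigma$.

Let $\hat p_t=K^{t-kZ}$, an upper bound on every $p_t(e)$. In round $t$, give each host edge a uniform mark $U_t(e)\in[0,1]$ and an independent uniform rank. The edge is a *candidate* if $U_t(e)\le\hat p_t$, and it is sampled if $U_t(e)\le p_t(e)$. We can list the candidates at a vertex in order of rank using Proposition 3.3: keep the edges whose generated value is at most $\min(\hat p_t,1)$, rescale these values, and draw the marks conditionally when needed.

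> **$\mathrm{Query}(v,t,\sigma)$.**
>
> 1. If $t>1$, call $\mathrm{Query}(v,t-1,1)$ to get $\chi_t(v)$ and the earlier partners of $v$.
> 2. For each $\mathcal R$, run the greedy oracle from $v$ on the candidates of rank at most $\sigma$. Use $\mathrm{Test}(\cdot,t)$ to recognize the sampled eligible edges. This finds the partners of $v$ in round $t$ up to rank $\sigma$.
> 3. If $\sigma=1$, also compute $\chi_{t+1}(v)$. For $t>1$, this calls $\mathrm{Query}(\cdot,t-1,1)$ on all partners of $v$.

> **$\mathrm{Test}(e,t)$.** Reject if $e\notin G$. Otherwise go through the stages $(t',\sigma')$ with $t'<t$ in order, calling $\mathrm{Query}(\cdot,t',\sigma')$ on both endpoints of $e$. Reject as soon as the answers imply $p_t(e)<U_t(e)$. If this never happens, report that $e$ is sampled, together with the $\chi_t$-colors of its endpoints.

The answers for rounds before $t$ determine $p_t(e)$ and both colors, so correctness follows by induction on $t$. Early rejection, an idea also used in the level tests of [KMNT20], is what keeps the cost low.

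### 5.2 Query Complexity of the Oracles

**Claim 5.2.** *For any constant $C$, with probability $1-n^{-C}$ the following hold for all vertices $v$ and stages $(t,\sigma)$:*
$$\sum_{e\ni v:\ e\text{ is }\sigma\text{-exposed}}p_t(e)=O\Big(\frac{\log n}\sigma\Big),\qquad\sum_{e\ni v}p_t(e)=O(K\log n).$$

*Proof.* Fix the earlier rounds, $v$, and $\mathcal R$. Reveal the sampled edges in increasing order of rank. An edge that has not appeared by rank $x$ appears at rate $p_t(e)/(1-xp_t(e))\ge p_t(e)$.

Consider the total $p_t$-weight of the eligible edges at $v$ with both endpoints unmatched. It only decreases. None of these edges has appeared yet, and if one appears the total drops to zero. So the total exceeds $w$ at rank $\sigma$ with probability at most $e^{-w\sigma}$. A union bound gives the first statement.

The second sum is at most $K$ for $t=1$. By the first statement with $\sigma=1$, it grows by $O(K\log n)$ per round. ∎

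*Proof of Theorem 5.1.* Let $F(v,t,\sigma)$ be the number of calls to Test during $\mathrm{Query}(v,t,\sigma)$, including nested calls. The running time is $\widetilde O(1+F(v,t,\sigma))$. We prove by induction on $t$ that
$$\mathbf E\sum_vF(v,t,\sigma)=\widetilde O(\sigma\hat p_tm). \tag{4}$$
This suffices, because $\hat p_T=K^Z=O(\Delta^{1/k})$. We always have $F\le n^{O(T)}$, so the event that Claim 5.2 fails contributes negligibly.

Since $H$ has bounded degree, Steps 1 and 3 contribute $\widetilde O(\hat p_{t-1}m)$. This is within the bound, as $\sigma\ge1/K$.

For Step 2, condition on the earlier rounds and on the marks $U_t$. This fixes the outcome and the number of nested calls of every $\mathrm{Test}(e,t)$. A candidate has rank at most $\sigma$ with probability $\sigma$, and the candidates with such ranks are in uniformly random order. By Proposition 3.2, each candidate is tested $O(\sigma\log n)$ times in expectation, summed over all start vertices. It remains to show that testing every candidate once costs $\widetilde O(\hat p_tm)$ calls in expectation.

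The expected number of candidates is at most $\hat p_tm$. Fix a stage $(t',\sigma')$ with $t'<t$. Let $\pi(e)$ be the probability, over $U_t(e)$ alone, that $e$ is a candidate whose test reaches this stage. We always have $\pi(e)\le p_{t'}(e)K^{t-t'}$. If $\sigma'>1/K$ and $e$ is not $(\sigma'/2)$-exposed in round $t'$, then the test has already learned that $e$ is blocked in that round, and $\pi(e)\le p_{t'}(e)K^{t-t'-1}$. Whether or not $\sigma'=1/K$, Claim 5.2 gives
$$\sum_{e\ni v}\pi(e)=O(K^{t-t'}\log n/\sigma')\quad\text{for every }v.$$
The quantities $F(v,t',\sigma')$ do not depend on $U_t$. So by induction this stage contributes
$$O(K^{t-t'}\log n/\sigma')\cdot\widetilde O(\sigma'\hat p_{t'}m)=\widetilde O(\hat p_tm).$$
Summing over the stages proves (4). Each of the $T$ induction steps loses a polylogarithmic factor. ∎

## 6 Our Estimators for the Adjacency List and Matrix Models

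*Proof of Theorem 1.1.* Let $k$ be the smallest integer $k\ge1/\epsilon$ that is large enough for Theorem 4.2(a), or let $k=2$ if $\epsilon=\frac12$. Let $\widehat M$ be the matching of $H$ given by Proposition 3.1, with a loss that is negligible next to the gain in Theorem 4.2.

A *trial* uses fresh randomness, picks a uniform vertex, and reports whether it is matched in $\widehat M$. Its mean is $2\,\mathbf E|\widehat M|/n$. A trial explores one constant-radius ball of $H$, and each vertex lies in $O(1)$ such balls. By Theorem 5.1, its expected time is $\widetilde O(1+\Delta^{1/k}m/n)$.

For parts 2 and 3, take $\log^3n$ independent trials. By the Chernoff bound they estimate $\mathbf E|\widehat M|$ within $O(n/\log n)$ w.h.p., and we subtract this error bound from the estimate. Part 2 uses $\Gamma=G$. Part 3 uses the complete graph as $\Gamma$, and $n$ in place of $\Delta$.

For part 1, first compute all degrees in $\widetilde O(n)$ time. Let $\Gamma=G$, restricted to its $n'\le2m$ non-isolated vertices. Greedy edge coloring shows that $\mu(G)\ge m/(2\Delta)$. Hence $\widetilde O(n'\Delta/m)$ trials estimate $\mathbf E|\widehat M|$ within any fixed relative error w.h.p., and we scale the estimate down accordingly. The trials take expected time $\widetilde O(\Delta^{1+1/k})$.

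In all cases, running $O(\log n)$ copies in parallel and returning the first answer makes the time bound hold w.h.p. ∎

## 7 The Lower Bound

We first build a constant-size template and then turn it into a hard distribution for matrix queries. A reduction extends the bound to list queries.

### 7.1 The Template

A *type* is a string $(a_0,\dots,a_L)\in\mathbb Z_g^{L+1}$. We take a left copy and a right copy of the set of types. The *weight* of a set of types, or of a matching between types, is its size divided by $g^{L+1}$.

A *template* specifies, for each $t\in\{0,\dots,L\}$, which left-right pairs of types are *linked at time $t$*. This may depend only on coordinates $0,\dots,t$ of the two types. A pair is *locked* if it is linked at some time $t$ and agrees in all coordinates after $t$.

**Lemma 7.1.** *For every rational $h\in(0,\frac18]$ there are a template with $L=O(h^{-3/2}\log(1/h))$ and a number $\tau\ge\frac1{10}$ with the following properties. The locked pairs have a vertex cover of weight $\tau$, and the linked pairs contain a matching of weight $(2-O(h))\tau$.*

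*Proof.* **The walk.** Let $s_0=0$ and $s_{i+1}=s_i+h+s_i^2$, up to the first index $N-1$ with $s_{N-1}\ge\frac12$. Then set $s_N=1$. The sequence passes $\sqrt h$ within $O(h^{-1/2})$ steps, and after that $1/s_i$ drops by at least $\frac12$ per step of the recurrence. So $N=O(h^{-1/2})$.

Put $x_{\pm i}=(1\pm s_i)/2$. Let $X$ be the nearest-neighbor martingale on this grid, absorbed at $0$ and $1$. Its starting point will be $x_*=x_{-(N-1)}\in[\frac1{16},\frac14]$.

Let $\Theta=8N/h$ and $\kappa=1/(32\Theta)$. Let $\rho$ be the exit time of the walk from an open interval with endpoints on the grid. We claim that
$$\mathbf E(1+\kappa)^\rho\le2,\quad\text{and}\quad\mathbf E(1+\kappa)^\rho\le1+\frac{s_i}{16}\ \text{ for the interval }(0,x_i)\text{ and start }x_{-i}. \tag{5}$$

All grid gaps are at least $h/2$. So $|X-x_j|$ grows by at least $h/2$ in a step from $x_j$, and it has zero drift elsewhere. The expected number of steps from $x_j$ before $\rho$ is thus at most $\frac2h\mathbf E|X_\rho-X_0|$. Summing over $j$ gives $\mathbf E\rho\le\frac\Theta2\mathbf E|X_\rho-X_0|\le\Theta$. In the second case of (5), $\mathbf E|X_\rho-X_0|=2\mathbf E(X_\rho-X_0)^+\le2s_i$, so $\mathbf E\rho\le s_i\Theta$.

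Now use the identity $(1+\kappa)^\rho=1+\kappa\sum_{j=1}^\rho(1+\kappa)^{\rho-j}$. By the Markov property, $\mathbf E(1+\kappa)^\rho\le1+\kappa E^*\,\mathbf E\rho$, where $E^*$ is the maximum of the left side over starting points. Truncating $\rho$ first to keep $E^*$ finite, we get $E^*\le2$, and (5) follows.

**The types.** Draw a birth time $B\ge0$ with $\Pr[B=t]\propto(1+\kappa)^{-t}$. The *value* is $0$ before time $B$, equals $x_*$ at time $B$, and then follows the walk. By (5), we can choose $L=O(\Theta\log(1/h))$ so that the walk is born and absorbed before time $L$ with probability at least $1-h$. We replace step $L$ by a jump from the current value $x$ to $1$ with probability $x$, and to $0$ otherwise. If $B\ge L$, the value stays $0$.

All probabilities are rational, so for a suitable $g$ a uniform type encodes this process. Coordinate $0$ gives $\min(B,L)$, and coordinate $t$ drives step $t$. Left types use the smallest symbols for the upward move, and right types use the smallest symbols for the downward move. Two types are linked at time $t$ if their values at time $t$ sum to $1$.

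Consider a pair that is linked at time $t$ and agrees afterwards. Either one value is already $1$, or both walks are in progress and move as mirror images by the symmetry of the grid. So the types of final value $1$ cover all locked pairs. Their total weight $\tau$ lies in $[2x_*(1-h),2x_*]$.

**The matching.** For now, let the process run forever without the final jump. Let $F_i(t)$ be the probability that it first visits $x_i$ at time $t$. Let $E_{i,t}$ be the event that this happens and that it never reaches $x_{i+1}$. For $|i|<N$ these events are disjoint, they end at value $0$, and $\Pr[E_{i,t}]=F_i(t)(1-x_i/x_{i+1})$. We claim that
$$\Pr[E_{-i,t}]\ge\Pr[E_{i,t}]\qquad(1\le i<N). \tag{6}$$

Delaying the birth by $j$ steps shows that $F_{-i}(t-j)\le(1+\kappa)^jF_{-i}(t)$. The walk visits $x_{-i}$ before $x_i$, and it gets from the first to the second with probability $x_{-i}/x_i\ge\frac1{16}$. So (5) gives
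$$F_i(t)\le\Big(\frac{x_{-i}}{x_i}+\frac{s_i}{16}\Big)F_{-i}(t)\le(1+s_i)\frac{x_{-i}}{x_i}F_{-i}(t)=(1-s_i)F_{-i}(t).$$
With $e_i=s_{i+1}-s_i$, it follows that
$$\Pr[E_{-i,t}]\ge\frac{e_{i-1}}{e_i}\cdot\frac{1+s_{i+1}}{(1-s_i)(1-s_{i-1})}\cdot\Pr[E_{i,t}].$$
For $i<N-1$ we have $e_i\le(1+2s_i)e_{i-1}$, and the second fraction is at least $1+2s_i$. For $i=N-1$ we have $e_{i-1}\ge\frac18$ and $e_i\le\frac12$, and the second fraction is at least $4$. This proves (6).

Now keep only the types absorbed before time $L$. For each $i\ge1$ and $t$, match as many left types of $E_{i,t}$ as possible to right types of $E_{-i,t}$, and do the same with the sides exchanged. These pairs are linked at time $t$. We have
$$\sum_{i\ge1,\,t}\Pr[E_{i,t}]=\frac{x_*}{x_1}-x_*=x_*\frac{1-h}{1+h}.$$
So by (6) this matching has weight at least $2x_*(1-2h)-2h$.

The matching uses only types of final value $0$, of weight at most $2x_*$ on each side. Such types of weight at least $1-3x_*\ge x_*$ remain on each side. We match all types of final value $1$ to them, using links at time $L$. This adds weight $\tau$, for a total of $(2-O(h))\tau$. ∎

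### 7.2 The Input Distributions

Fix a template from Lemma 7.1 and let $K=n^{1/(3L+2)}$. Take $n$ left and $n$ right vertices, and make the following choices independently.

- Each vertex $v$ gets a uniform type $a(v)$. For each $r\in[L]$, it is *wild at $r$* with probability $h/L$.
- Each left-right pair gets *level* $t\in\{0,\dots,L\}$ with probability $K^{L-t}(\log n)/n$. Otherwise it has no level.
- In the YES distribution, a pair of level $t$ is *scrambled* with probability $K^{t-L}$. In the NO distribution, no pair is scrambled.

A pair $uv$ of level $t$ has a *report* for each coordinate $r>t$. The report is a fresh uniform element of $\mathbb Z_g$ if the pair is scrambled or an endpoint is wild at $r$. Otherwise it is $a_r(u)-a_r(v)$. The pair is an edge of $G$ if its types are linked at time $t$ and all its reports are zero.

**Claim 7.2.** *With probability $1-o(1)$, we have $\mu(G)\le(1+O(h))\tau n$ under NO, and $\mu(G)\ge(2-O(h))\tau n$ under YES.*

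*Proof.* Under NO, every edge joins locked types or has an endpoint that is wild somewhere. This gives a vertex cover of size $(\tau+2h+o(1))n$.

Under YES, condition on the types and the wildness. Each pair with linked types is then an edge independently with probability at least $g^{-L}(\log n)/n$. By a union bound, any two sets of $n/\sqrt{\log n}$ vertices from two linked types span an edge. So each matched pair of types in Lemma 7.1 yields a matching of size $(g^{-L-1}-o(1))n$. ∎

### 7.3 Indistinguishability

**Lemma 7.3.** *For a deterministic algorithm making at most $nK/\log^4n$ matrix queries, the distributions of the transcript under YES and NO have total variation distance $o(1)$.*

*Proof.* We strengthen the oracle. A query to a pair of level $t$ reveals $t$, coordinates $0,\dots,t$ of both types, and all reports of the pair. We then call the pair *found*. A query to a pair without a level reveals only that fact.

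Let $b_t=K^{L-t+1}/\log^2n$. Call a transcript *good* if the found pairs form a forest and, for every $t$, at most $b_t$ of them have level $t$ or more.

The level of a new pair is independent of the past. So the counting conditions hold with probability $1-o(1)$, by Markov's inequality. While they hold, at most $4b_0^2$ distinct queries join two endpoints of found pairs. Thus a cycle is found with probability $O(b_0^2K^L(\log n)/n)=o(1)$. It therefore suffices to show that every good transcript is at least $1-o(1)$ times as likely under YES as under NO.

Fix a good transcript. Its probability is the probability that a fixed set of pairs gives fixed answers. Condition on the levels of these pairs, which have the same probability under both distributions. Let $J$ be the set of scrambled found pairs. Given $J$, the observations about different coordinates are independent.

Fix a coordinate $r\ge1$. *Mark* the endpoints of found pairs of level at least $r$. The observations about coordinate $r$ are the symbols $a_r$ of the at most $2b_r$ marked vertices, and the reports on the forest of found pairs of level less than $r$.

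Repeatedly delete unmarked leaves from this forest. The report on each deleted edge is uniform and independent of all remaining observations, whatever $J$ is. Split the rest of the forest at its *key* vertices, which are those that are marked or have degree at least three. This gives at most $4b_r$ paths. Call a path *short* if it has at most $C\log n$ edges, for a large constant $C$.

Condition on the symbols and the wildness of the key vertices in coordinate $r$. The reports on different paths are then independent. Consider a path with $\ell$ edges. If some interior vertex is wild at $r$, all $\ell$ reports are independent and uniform. In any case, the first $\ell-1$ reports are. So for every $J$, the observed reports on the path have probability
$$g^{-\ell}\big(1\pm g(1-h/L)^{\ell-1}\big).$$
For a path that is not short, this is $g^{-\ell}(1\pm n^{-2})$.

Suppose that $J$ avoids all short paths for all coordinates. There are $O(n)$ paths in total, so the probability of the transcript given $J$ is $1\pm o(1)$ times its probability given $J=\emptyset$. The latter is its probability under NO. Finally, the paths for coordinate $r$ consist of pairs of level at most $r-1$. So under YES, the probability that $J$ meets a short path is at most
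$$\sum_{r=1}^L4b_r\cdot C\log n\cdot K^{r-1-L}=O(1/\log n).\qquad∎$$

### 7.4 Allowing Adjacency List Queries

*Proof of Theorem 1.2.* We use an edge-switching construction similar to the reductions in [Beh21, BRRS23]. Let $z=\lceil1/h\rceil$. Build a graph $G^+$ with vertices $u_{abi},v_{abj}$ and dummy vertices $u'_{ai},v'_{bj}$, for $a,b\in[z]$ and $i,j\in[n]$. For each $(a,b,i,j)$, add two edges:

- $u_{abi}v_{abj}$ and $u'_{ai}v'_{bj}$, if left vertex $i$ and right vertex $j$ are adjacent in $G$;
- $u_{abi}v'_{bj}$ and $u'_{ai}v_{abj}$, otherwise.

The graph $G^+$ is simple and bipartite, and it has $\Theta(n)$ vertices. The neighbors of each vertex are indexed by the tuples $(a,b,i,j)$ that extend its subscripts. So its degrees do not depend on $G$, and each list or matrix query to $G^+$ takes at most one matrix query to $G$.

Deleting the $2zn$ dummy vertices leaves $z^2$ disjoint copies of $G$. Hence
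$$z^2\mu(G)\le\mu(G^+)\le z^2(\mu(G)+2hn).$$
By Claim 7.2, $\mu(G^+)$ is $\Omega(n)$ under YES, and is smaller by a factor of at least $2-O(h)$ under NO. Take $h$ to be a sufficiently small constant multiple of $\delta$. Then a $(\frac12+\delta,o(n))$-approximation distinguishes the two distributions. Fixing the coins of the algorithm and applying Lemma 7.3, this takes more than $n^{1+1/(3L+2)}/\log^4n$ queries, where $L=O(\delta^{-3/2}\log(1/\delta))$. ∎

## 8 Conclusion

We showed that $\frac12$ is the best ratio for estimating maximum matching size in $n^{1+o(1)}$ time, and that $n^{1+\epsilon}$ time buys an advantage of $\epsilon^{2/3+o(1)}$. We leave open the exact lower order factor, and whether the trade-off can be achieved with moderate hidden constants. The optimal ratio for a fixed exponent also remains unknown. For instance, is a $\frac23$-approximation possible in $\widetilde O(n^{3/2})$ time?
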